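\documentclass[a4paper,12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\usepackage[T1]{fontenc}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Capa}{Cap}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\title{The sharp complex Alexandrov-Bakelman-Pucci estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove an Alexandrov-Bakelman-Pucci type estimate for plurisubharmonic functions with the best constant for every exponent $p>1$, and in fact for every prescribed distribution of the Monge-Amp\`ere density. Neither continuity nor boundedness is assumed. The proof rests on an extension to $\C^n$ of P\'olya's inequality between area and capacity. As a corollary we show that concentric balls minimize the Bedford-Taylor capacity among compact subsets of a ball with given volume.
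\end{abstract}
\maketitle

\section{Introduction}

The Alexandrov-Bakelman-Pucci (ABP) estimate controls how far a function can drop below its boundary values by an integral of its Hessian determinant over a contact set. For continuous plurisubharmonic functions such an estimate is due to Y.~Wang \cite{Wan12}, and S.~Dinew and \.Z.~Dinew \cite{DD19} removed the continuity assumption. They showed that if $u$ is a bounded plurisubharmonic function in a bounded domain $\Omega\subset\C^n$ and $(dd^cu)^n\le f\in L^2(\Omega)$, then
\begin{equation}\label{DD}
\sup_\Omega u^-\le\sup_{\partial\Omega}(u_*)^-+C\diam(\Omega)\,\|f\chi_{\{\Gamma_{u_*}=\widetilde{u_*}\}}\|_{L^2(\Omega)}^{1/n}.
\end{equation}
Here $u^-=\max\{-u,0\}$, $u_*$ is the lower semicontinuous regularization, and $\Gamma_{u_*}$ is a convex envelope. As in \cite{DD19} we take $dd^c=2i\partial\bar\partial$ and identify densities with measures.

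The convex contact set is too small to allow any exponent below $2$: for $u=\|z\|-1$ it is a single point \cite[Example 13]{DD19}. On the other hand, Ko\l odziej's estimate \cite{Kol98}, where one integrates over all of $\Omega$, holds for every $p>1$ and in suitable Orlicz spaces. J.~Liu \cite{Liu24} proved an ABP estimate in this range for functions of class $C^2$, integrating over the set where the complex Hessian is definite. These arguments do not give the best constants.

For $n=1$ the best constants come from Talenti's theorem \cite{Tal76}, which says that the radial case is the worst one. For $n\geq2$ the usual symmetrization argument is not available. Berman and Berndtsson \cite{BB14} proved that symmetrization decreases the Monge-Amp\`ere energy of \emph{$S^1$-invariant} functions in the ball. Without symmetry, the sharp logarithmic Moser-Trudinger inequality in the unit ball $B_1$ was obtained very recently by Chen and Ma \cite{CM26} and by Deng, Wang, Wang and Zhou \cite{DWWZ26}. Improving on \cite{ACKPZ09}, the latter authors deduced that for compact $K\subset B_1$
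\begin{equation}\label{DWWZ}
|K|\le e^{1+\frac12+\dots+\frac1n}\,|B_1|\exp\left(-4\pi n\Capa(K,B_1)^{-1/n}\right),
\end{equation}
where $|\cdot|$ is the Lebesgue measure. For an exact comparison with the radial case one needs this inequality without the first factor.

In this paper we prove the exact comparison in all dimensions. Let $D\supseteq\Omega$ be a bounded hyperconvex domain, for instance a ball or the convex hull of $\Omega$. Suppose that $b:=\sup_{\partial\Omega}(u_*)^-$ is finite, where $u_*(\zeta)=\liminf_{\Omega\ni z\to\zeta}u(z)$. Let $\tilde u$ be $\min\{u+b,0\}$ extended by zero to $D$, and put
$$P\tilde u:=\sup\{v\in PSH(D):v\le\tilde u\},\qquad \cC:=\{z\in\Omega:P\tilde u(z)=\tilde u(z)<0\},$$
with $\sup\emptyset=-\infty$. We call $\cC$ the \emph{plurisubharmonic contact set}.

The size of a bounded open set $U$ will be measured by its \emph{transfinite radius} $R(U)$, defined in \eqref{radius} below. This is the inner Fekete-Leja transfinite diameter, normalized so that a ball of radius $r$ has $R=r$. We write $\omega_{2n}=\pi^n/n!$. By $\mathcal D(\Omega)$ we denote B\l ocki's class \cite{Blo06} of plurisubharmonic functions for which $(dd^cu)^n$ is well defined. It contains all locally bounded ones. Our main theorem is the following.

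\begin{theorem}\label{main}
Let $\Omega\subseteq D$ be as above, and let $u\in\mathcal D(\Omega)$ or $u\in C^2(\Omega)$, with $b<\infty$. Suppose that $(dd^cu)^n\le f$ as measures on $\cC$, where $f\ge0$ is measurable, and put
$$F(y):=\sup\Big\{\int_Ef:\ E\subseteq\cC,\ |E|\le y\Big\}.$$
Then
\begin{equation}\label{abp}
\sup_\Omega u^-\le\sup_{\partial\Omega}(u_*)^-+\frac1{4\pi n}\int_0^{\omega_{2n}R(D)^{2n}}F(y)^{1/n}\,\frac{dy}y,
\end{equation}
and $R(D)\le\frac12\diam(D)$. If $\Omega=D$ is a ball and $f$ is any integrable, radially non-increasing function, then equality holds for the radial solution of $(dd^cu)^n=f$ with zero boundary values.
\end{theorem}

In the ball there are essentially no other extremals, see Theorem \ref{equality}. For $1<p\le\infty$ and $\frac1p+\frac1q=1$ let
$$\kappa(n,p):=\sup\Big\{\int_0^1\Big(\int_0^yg\Big)^{1/n}\frac{dy}y:\ g\ge0,\ \|g\|_{L^p(0,1)}=1\Big\}.$$
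H\"older's inequality gives $\kappa(n,p)\le nq$.

\begin{corollary}\label{Lp}
In Theorem \ref{main} let $D$ be the convex hull of $\Omega$. For every $1<p\le\infty$
$$\sup_\Omega u^-\le\sup_{\partial\Omega}(u_*)^-+\frac{\kappa(n,p)}{4\pi n}\Big(\frac{\pi}{4\sqrt[n]{n!}}\Big)^{1/q}\diam(\Omega)^{2/q}\,\|f\chi_\cC\|_{L^p(\Omega)}^{1/n},$$
and the constant is the best possible for all $n$ and $p$.
\end{corollary}

The set $\cC$ is in general larger than the convex contact set, as it must be for $p<2$. Theorem \ref{main} also yields \eqref{DD} itself under weaker assumptions: $u$ need not be bounded, and nothing is required of $(dd^cu)^n$ outside $\cC$ (Corollary \ref{convex}).

The main geometric ingredient is the following inequality, which for $n=1$ is P\'olya's bound of area by logarithmic capacity. By an \emph{ellipsoid} we mean the image of a ball under an invertible complex affine map.

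\begin{theorem}\label{polya}
Every non-empty bounded open set $U\subset\C^n$ satisfies $|U|\le\omega_{2n}R(U)^{2n}$. Equality holds if and only if $U$ is an ellipsoid up to a null set.
\end{theorem}

As one application we remove the extra factor from \eqref{DWWZ}.

\begin{theorem}\label{isocap}
If $K$ is a compact subset of a bounded hyperconvex domain $D$, then
$$|K|\le\omega_{2n}R(D)^{2n}\exp\left(-4\pi n\Capa(K,D)^{-1/n}\right),$$
with equality for concentric balls.
\end{theorem}

In the last section we also prove a P\'olya-Szeg\H o type principle without $S^1$-invariance. We show there that for $n\geq 2$ the number $\omega_{2n}R(D)^{2n}$ in \eqref{abp} cannot be replaced by $|D|$, even at the cost of a constant.

\section{Proof of the main theorem}

Put $\MA(v):=(2\pi)^{-n}(dd^cv)^n$. We use the following standard properties of locally bounded plurisubharmonic functions, see \cite{BT82,BT87,GZ17}.
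\begin{itemize}
\item[(P1)] If $v,v'$ are bounded in a bounded open set and $\liminf(v-v')\ge0$ at its boundary, then $\int_{\{v<v'\}}\MA(v')\le\int_{\{v<v'\}}\MA(v)$.
\item[(P2)] If $v\le v'$, then $\MA(v)\le\MA(v')$ on $\{v=v'\}$.
\item[(P3)] Such functions are quasi-continuous. If $v_j\downarrow v$, then $v_j\MA(v_j)\to v\MA(v)$ weakly, and $g\MA(v_j)\to g\MA(v)$ for every bounded quasi-continuous $g$.
\end{itemize}

Let $\psi=\frac12\log(1+\|z\|^2)$. The form $\frac1{2\pi}dd^c\psi$ extends to the Fubini-Study form $\theta$ on $\PP^n=\C^n\cup H$, where $H\cong\PP^{n-1}$. For a bounded $\theta$-plurisubharmonic function $\varphi$ on $\PP^k$ write $\theta_\varphi=\theta+\frac1{2\pi}dd^c\varphi$ and
$$E_k(\varphi):=\frac1{k+1}\sum_{j=0}^k\int_{\PP^k}\varphi\,\theta_\varphi^j\wedge\theta^{k-j}.$$
This functional is non-decreasing, and $E_k(\varphi)-E_k(\varphi')\ge\int(\varphi-\varphi')\theta_\varphi^k$, see \cite{BBGZ13}.

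We need two deeper results. The first is the Ohsawa-Takegoshi theorem in the form proved in \cite{Blo13}.

\begin{theorem}\label{OT}
Let $X\subset\{(t,z)\in\C\times\C^k:|t|<1\}$ be a bounded pseudoconvex domain. Every $L^2$ holomorphic function $g$ on $X_0=X\cap\{t=0\}$ has a holomorphic extension $\Phi$ to $X$ with $\int_X|\Phi|^2\le\pi\int_{X_0}|g|^2$.
\end{theorem}

The second is the Ding-Tian inequality \cite{DT92} on projective space, together with the Bando-Mabuchi theorem \cite{BM87}. For non-smooth potentials see \cite{BBGZ13,Ber15}.

\begin{theorem}\label{DT}
A bounded $\theta$-plurisubharmonic function $\rho$ on $\PP^{n-1}$ satisfies
$$\int_{\PP^{n-1}}e^{-2n\rho}\,\theta^{n-1}\le e^{-2nE_{n-1}(\rho)},$$
with equality if and only if $\rho([z])=\log(\|Az\|/\|z\|)$ for some $A\in GL(n,\C)$.
\end{theorem}

The next lemma is known, compare \cite{CKZ11,GLZ19}. We recall the short proof.

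\begin{lemma}\label{envelope}
Let $h$ be bounded, upper semicontinuous and quasi-continuous on a bounded domain (respectively, on $\PP^n$). The supremum $Ph$ of its plurisubharmonic (respectively, $\theta$-plurisubharmonic) minorants is itself such a minorant, and its Monge-Amp\`ere measure is carried by $\{Ph=h\}$.
\end{lemma}

\begin{proof}
The first claim holds because $(Ph)^*\le h$. Take bounded continuous $h_j\downarrow h$, so that $Ph_j\downarrow Ph$. By balayage the Monge-Amp\`ere measure of $Ph_j$ vanishes on the open set $\{Ph_j<h_j\}$. Hence its product with $(h-Ph_i)^+$ is zero for $j\ge i$. Let $j\to\infty$, using (P3), and then $i\to\infty$.
\end{proof}

Let $\mathcal L^+$ be the class of $V\in PSH(\C^n)$ for which $\varphi_V:=V-\psi$ is bounded. Then $\varphi_V$ extends to a bounded $\theta$-plurisubharmonic function on $\PP^n$, and $\MA(V)$ is a probability measure. The restriction $\rho_V:=\varphi_V|_H$ is the \emph{Robin function} of $V$. The function
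$$\hat V(t,z):=\varphi_V([t:z])+\tfrac12\log(|t|^2+\|z\|^2)$$
is plurisubharmonic and logarithmically homogeneous on $\C^{n+1}$, and $\hat V(1,z)=V(z)$.

For a non-empty bounded open set $U$ the extremal function
$$V_U:=\sup\{v\in PSH(\C^n):\ \sup(v-\psi)<\infty,\ v\le0\text{ on }U\}$$
belongs to $\mathcal L^+$ and vanishes on $U$. We define
\begin{equation}\label{radius}
R(U):=\exp\left(-E_{n-1}(\rho_{V_U})\right),\qquad I(U):=\{z\in\C^n:\hat V_U(0,z)<0\}.
\end{equation}
Both are increasing in $U$ and unchanged by translations of $U$. The interpretation of $R$ as a transfinite diameter is Rumely's formula \cite{Rum07,DR07}, which we shall not need.

Let $\ell$ be a linear form of norm one and let $K=\overline{\ell(U)}\subset\C$. The logarithmic capacity of $K$ is at most $\frac12\diam(U)$ \cite[Section 5.3]{Ran95}, and its Green function with pole at infinity satisfies $g_K\circ\ell\le V_U$. By upper semicontinuity $\hat V_U(0,z)\ge\log|\ell(z)|-\log(\frac12\diam(U))$. As $\ell$ is arbitrary, $\rho_{V_U}\ge-\log(\frac12\diam(U))$, and so
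\begin{equation}\label{isodiam}
R(U)\le\tfrac12\diam(U).
\end{equation}

The radius can also be computed on $\PP^n$. For $V\in\mathcal L^+$ put
$$\cE(V):=(n+1)E_n(\varphi_V)+\int\psi\,\theta^n.$$
Let $\varphi=\varphi_V$ and $T=\sum_{j=0}^{n-1}\theta_\varphi^j\wedge\theta^{n-1-j}$. On $\PP^n$ we have $\frac1{2\pi}dd^c\psi=\theta-[H]$, and the integration by parts formula of Bedford and Taylor \cite[Theorem 5.5]{BT88} gives
$$\int\psi\,(\theta_\varphi^n-\theta^n)=\int_{\PP^n}\varphi\,\theta\wedge T-\int_H\varphi\,T=(n+1)E_n(\varphi)-\int\varphi\,\theta_\varphi^n-nE_{n-1}(\rho_V).$$
In other words $\cE(V)=\int V\MA(V)+nE_{n-1}(\rho_V)$. If $K_j\uparrow U$ are finite unions of closed balls, then $V_{K_j}\MA(V_{K_j})=0$ and $V_{K_j}\downarrow V_U$. Hence $V_U\MA(V_U)=0$ by (P3), and, as in \cite{BB10},
\begin{equation}\label{energy}
\cE(V_U)=-n\log R(U).
\end{equation}

The key step is a comparison of $U$ with the balanced domain $I(U)$, which supplies the missing $S^1$-symmetry. We use the tensor power trick, applied to Bergman kernel estimates in \cite{Blo14}.

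\begin{lemma}\label{indicatrix}
Suppose that the barycenter of $U$ is the origin. If $\ell$ is the constant $1$ or a complex linear form, then
$$\int_U|\ell|^2\le\int_{I(U)}|\ell|^2.$$
In particular $|U|\le|I(U)|$.
\end{lemma}

\begin{proof}
For $N\ge1$ consider the bounded, balanced, pseudoconvex domain
$$X=\{(t,z^1,\dots,z^N)\in\C\times(\C^n)^N:\ |t|<1,\ \hat V_U(t,z^i)<0\text{ for all }i\}.$$
Then $X_0=I(U)^N$. The polynomial $g=\ell(z^1)\cdots\ell(z^N)$ is homogeneous of degree $d$, where $d=0$ or $d=N$. Let $\Phi$ be its extension given by Theorem \ref{OT}. Homogeneous polynomials of different degrees are orthogonal in $L^2(X)$, so we may replace $\Phi$ by its homogeneous part of degree $d$.

If $d=0$, then $\Phi=1$. If $d=N$, then $\Phi(1,\cdot)-g$ has degree less than $N$. Each of its monomials therefore omits one of the blocks $z^i$, and is orthogonal to $g$ in $L^2(U^N)$ because $\int_U\ell=0$. In both cases $\int_{U^N}|\Phi(1,\cdot)|^2\ge\int_{U^N}|g|^2$.

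Since $V_U=0$ on $U$, the domain $X$ contains the points $(t,tz)$ with $0<|t|<1$ and $z\in U^N$. Consequently
\begin{align*}
\pi\Big(\int_{I(U)}|\ell|^2\Big)^N\ge\int_X|\Phi|^2&\ge\int_{\{|t|<1\}}|t|^{2nN+2d}\cdot\int_{U^N}|\Phi(1,\cdot)|^2\\
&\ge\frac\pi{nN+d+1}\Big(\int_U|\ell|^2\Big)^N.
\end{align*}
Take $N$-th roots and let $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{polya}]
Move the barycenter to the origin and write $\rho=\rho_{V_U}$. Lemma \ref{indicatrix}, polar coordinates and Theorem \ref{DT} give
$$|U|\le|I(U)|=\omega_{2n}\int_{\PP^{n-1}}e^{-2n\rho}\theta^{n-1}\le\omega_{2n}R(U)^{2n}.$$
If equality holds, then $I(U)=\{\|Az\|<1\}$ and $|U|=|I(U)|$. Applying Lemma \ref{indicatrix} to the components of $Az$ we get
$$\int_U(\|Az\|^2-1)\le\int_{I(U)}(\|Az\|^2-1).$$
As $I(U)$ is exactly the set where the integrand is negative, $U=I(U)$ up to a null set.

Conversely, the ellipsoid $\{\|Az\|<1\}$ has extremal function $\log^+\|Az\|$ and gives equality. By the monotonicity of $R$, so do its open subsets of full measure.
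\end{proof}

Next we estimate the growth of $R$ along sublevel sets. For $n=1$ this is a form of Gr\"otzsch's inequality. A comparison of relative capacities of sublevel sets plays a similar role in \cite{DWWZ26}. Differentiating the energy of an envelope is an idea from \cite{BB10}.

\begin{lemma}\label{growth}
Let $w$ be a bounded plurisubharmonic function in a bounded domain $G$ such that $G_t:=\{w<t\}\subset\subset G$ for all $t<0$. Put $m(t):=\int_{G_t}\MA(w)$. If $\inf w<s<0$, then $m(s)>0$ and
$$\log\frac{R(G)}{R(G_s)}\ge\int_s^0m(t)^{-1/n}\,dt.$$
\end{lemma}

\begin{proof}
Applying (P1) to $w$ and $s+\delta(\|z\|^2-\sup_G\|z\|^2)$ with small $\delta>0$ shows that $m(s)>0$.

Fix $0<\eps<-s/2$ and a constant $\Lambda>\sup(V_{G_s}-\psi)$. Choose $k$ so large that
$$k\eps^2/2\ge \Lambda+\sup_G\psi\qquad\text{and}\qquad k\eps\ge m(s)^{-1/n}.$$
For $t\in[s,-2\eps]$ consider the plurisubharmonic function $Q_t:=\frac k2((w-t)^+)^2$ on $G$. Let $h_t=\min\{Q_t-\psi,\Lambda\}$ on $G$ and $h_t=\Lambda$ on $\PP^n\setminus G$. Since $h_t=\Lambda$ outside $G_{-\eps}\subset\subset G$, Lemma \ref{envelope} applies to $h_t$. Put
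$$W_t:=\psi+Ph_t\in\mathcal L^+,\qquad\nu_t:=\MA(W_t).$$
We have $W_t\le Q_t=0$ on $G_s$ and $V_G-\psi\le h_t$, so
\begin{equation}\label{sandwich}
V_G\le W_t\le V_{G_s}.
\end{equation}
In particular $Ph_t<\Lambda$. Thus the probability measure $\nu_t$ is carried by $\{z\in G:W_t=Q_t\}$, and $\nu_t\le\MA(Q_t)$ by (P2).

Put $M=m(t+\eps)$. We claim that
\begin{equation}\label{mass}
\nu_t(G_{t+x})\le(kx)^nM\qquad\text{for }0<x\le\eps.
\end{equation}
Let $\eta(\tau)=\frac k2(\tau^+)^2$ for $\tau\le x$ and $\eta(\tau)=kx\tau-\frac k2x^2$ for $\tau\ge x$. This function is convex and non-decreasing. The plurisubharmonic functions $v=kx(w-t)-\frac k2x^2$ and $v'=\eta(w-t)$ coincide outside $G_{t+x}$, while $v<v'=Q_t$ on the open set $G_{t+x}$. By (P1), $\int_{G_{t+x}}\MA(Q_t)\le(kx)^nm(t+x)$, which proves \eqref{mass}.

Since $M^{-1/n}\le k\eps$, it follows that
\begin{equation}\label{mean}
\int k(w-t)^+d\nu_t=\int_0^\infty\nu_t\big(\{w\ge t+\tfrac\tau k\}\big)\,d\tau\ge\int_0^{M^{-1/n}}(1-\tau^nM)\,d\tau=\frac{nM^{-1/n}}{n+1}.
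\end{equation}
The function $e(t):=\cE(W_t)$ is non-increasing. For $t<t'$ we have $W_{t'}\le Q_{t'}$ on $G$, so
$$e(t)-e(t')\ge(n+1)\int(W_t-W_{t'})\,d\nu_t\ge(n+1)\int(Q_t-Q_{t'})\,d\nu_t.$$
Divide by $t'-t$ and let $t'\downarrow t$. By \eqref{mean}, $-e'(t)\ge n\,m(t+\eps)^{-1/n}$ wherever $e$ is differentiable. Using \eqref{energy}, \eqref{sandwich} and the monotonicity of $e$ we obtain
$$n\log\frac{R(G)}{R(G_s)}=\cE(V_{G_s})-\cE(V_G)\ge e(s)-e(-2\eps)\ge n\int_{s+\eps}^{-\eps}m(t)^{-1/n}dt.$$
It remains to let $\eps\to0$.
\end{proof}

For $w$ as in Lemma \ref{growth} and $\inf w<t<0$, Theorem \ref{polya} now gives
\begin{equation}\label{volume}
|G_t|\le\omega_{2n}R(G_t)^{2n}\le Y(t):=\omega_{2n}R(G)^{2n}\exp\Big(-2n\int_t^0m^{-1/n}\Big).
\end{equation}
Let $\inf w<s<s'\le0$, and suppose that $(2\pi)^nm(t)\le F_1(|G_t|)$ for $s<t<s'$, where $F_1$ is continuous and non-decreasing. The function $Y$ is Lipschitz on $[s,0]$ and $Y'/Y=2n\,m^{-1/n}$ almost everywhere. Hence
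\begin{equation}\label{ode}
s'-s=\frac1{2n}\int_s^{s'}m^{1/n}\,\frac{Y'}Y\,dt\le\frac1{4\pi n}\int_{Y(s)}^{Y(s')}F_1(y)^{1/n}\frac{dy}y.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
The bound on $R(D)$ is \eqref{isodiam}. Replacing $u$ by $u+b$ we may assume that $b=0$, so that $\{u<t\}\subset\subset\Omega$ for $t<0$. We may also assume that $f\chi_\cC$ is integrable, since otherwise $F=\infty$ on $(0,\infty)$. Then $F$ is the primitive of the non-increasing rearrangement of $f\chi_\cC$, so it is continuous and concave. Put $S=\omega_{2n}R(D)^{2n}$. It suffices to prove that
\begin{equation}\label{talenti}
-s\le\frac1{4\pi n}\int_{|\{u<s\}|}^SF(y)^{1/n}\frac{dy}y\qquad\text{whenever }\inf u<s<0.
\end{equation}

Suppose first that $u$ is bounded below, which is automatic if $u\in C^2(\Omega)$. Then $\tilde u$ is bounded, upper semicontinuous and quasi-continuous on $D$. Let $w=P\tilde u$. If $\varrho$ is a negative plurisubharmonic exhaustion of $D$ and $\eps>0$, then $C\varrho-\eps\le\tilde u$ for large $C$. Thus $w$ tends to $0$ at $\partial D$, and Lemma \ref{growth} applies with $G=D$. We claim that
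\begin{equation}\label{contact}
(dd^cw)^n\le\chi_\cC\,(dd^cu)^n\qquad\text{on }\{w<0\}.
\end{equation}
By Lemma \ref{envelope} we only have to compare the two measures on $\cC$. For plurisubharmonic $u$ this is (P2). If $u\in C^2(\Omega)$, then $dd^cu\ge0$ at the points of $\cC$, since $u$ touches $w$ from above there. So for $\delta>0$ the function $u+\delta\|z\|^2$ is plurisubharmonic near $\cC$, and on $\cC$ we get from (P2)
$$(dd^cw)^n\le(dd^c(w+\delta\|z\|^2))^n\le(dd^c(u+\delta\|z\|^2))^n.$$
Letting $\delta\to0$ proves \eqref{contact}. It follows that $(2\pi)^nm(t)\le F(|G_t|)$. Since $|\{u<s\}|\le|G_s|\le Y(s)$, inequality \eqref{ode} with $s'=0$ gives \eqref{talenti}.

Now let $u\in\mathcal D(\Omega)$ be arbitrary and put $\mu=(dd^cu)^n$. For $k\geq1$ let $u_k=\max\{u,-k\}$ and $w_k=P\tilde u_k$, and let $\cC_k$ be the contact set of $u_k$. Then $w_k\downarrow P\tilde u$. We have $(dd^cu_k)^n=\mu$ on $\{u>-k\}$ by \cite[Theorem 4.1]{KH09}. Take a test function equal to $1$ near the closure of $\{u<-1/2\}$. By Stokes' theorem its integral against $(dd^cu_k)^n$ does not depend on $k$, and so it equals its integral against $\mu$. Therefore $(dd^cu_k)^n$ and $\mu$ give the same mass to $\{u\le-k\}$.

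Fix $0<\eps<-s$. By \eqref{contact} applied to $u_k$, for $t<-\eps$ we get
$$\int_{\{w_k<t\}}(dd^cw_k)^n\le F(|\{w_k<t\}|)+\delta_k,$$
where
$$\delta_k:=\mu\big(\{u<-\eps\}\cap(\cC_k\setminus\cC)\big)+\mu(\{u\le-k\}).$$
A point lying in infinitely many $\cC_k$ lies in $\cC$. The set $\{u=-\infty\}$ is a Lebesgue null subset of $\cC$, hence it is $\mu$-null. Thus $\delta_k\to0$ by dominated convergence. For $k>-s$ we have $\{u<s\}\subseteq\{w_k<s\}$, and \eqref{ode} gives
$$-\eps-s\le\frac1{4\pi n}\int_{|\{u<s\}|}^S(F(y)+\delta_k)^{1/n}\frac{dy}y.$$
The lower limit is positive, so letting $k\to\infty$ and then $\eps\to0$ proves \eqref{talenti}.

Finally, let $\Omega=D$ be a ball centered at $0$, and let $f$ be integrable and radially non-increasing. With $F(|B_r|)=\int_{B_r}f$ put
\begin{equation}\label{radial}
v_F(z):=-\frac1{4\pi n}\int_{\omega_{2n}\|z\|^{2n}}^{|D|}F(y)^{1/n}\frac{dy}y.
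\end{equation}
This is a convex non-decreasing function of $\log\|z\|$, with slope $\frac1{2\pi}F(|B_r|)^{1/n}$ at $\|z\|=r$. Hence $v_F\in\mathcal D(D)$ and $\int_{B_r}(dd^cv_F)^n=F(|B_r|)$, that is, $(dd^cv_F)^n=f$. Its contact set is $D$ unless $f=0$, and \eqref{abp} is an equality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Lp}]
Rescaling $(0,S)$ to $(0,1)$ bounds the integral in \eqref{abp} by $\kappa(n,p)S^{1/(nq)}\|f\chi_\cC\|_{L^p}^{1/n}$. Moreover $S\le\omega_{2n}(\frac12\diam(\Omega))^{2n}$, with equality for balls. The supremum defining $\kappa(n,p)$ may be taken over non-increasing $g$, so the functions \eqref{radial} show that the constant cannot be lowered.
\end{proof}

\section{Applications and remarks}

\begin{proof}[Proof of Theorem \ref{isocap}]
We may assume that $|K|>0$. The regularized relative extremal function $w$ of $K$ in $D$ tends to $0$ at $\partial D$, equals $-1$ almost everywhere on $K$, and satisfies $\int_D(dd^cw)^n=\Capa(K,D)$. Apply \eqref{volume} and let $t\downarrow-1$. For balls, use $\Capa(\overline B_r,B_1)=(2\pi/\log\frac1r)^n$.
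\end{proof}

The Schwarz symmetrization of a plurisubharmonic function need not be plurisubharmonic \cite{BB14}. The following substitute requires no symmetry.

\begin{corollary}
Let $w<0$ be a bounded plurisubharmonic function in a bounded domain $G$, tending to $0$ at $\partial G$. There is a radial plurisubharmonic function $v$ in $B_{R(G)}$, with zero boundary values, such that for all $t<0$
$$\int_{\{v<t\}}(dd^cv)^n=\int_{\{w<t\}}(dd^cw)^n\qquad\text{and}\qquad|\{w<t\}|\le|\{v<t\}|.$$
\end{corollary}

\begin{proof}
The function $t\mapsto\log R(G)-\int_t^0m^{-1/n}$ is concave and strictly increasing on $(\inf w,0)$. Its inverse $\gamma$, extended to the left by $\inf w$ if necessary, is convex. Since $m$ is left continuous, the left derivative of $\gamma$ at $\gamma^{-1}(t)$ is $m(t)^{1/n}$. Take $v=\gamma(\log\|z\|)$ and use \eqref{volume}.
\end{proof}

Thus $v$ has the same mass and the same energies $\int(-v)^\alpha(dd^cv)^n$ as $w$. In particular the best constants in the Sobolev, Moser-Trudinger and Brezis-Merle inequalities for the complex Monge-Amp\`ere operator in the ball are those for radial functions.

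We return to the convex contact set. In \cite{DD19} one fixes a ball $B_d\supset\supset\Omega$, and $\Gamma_{u_*}$ is the largest convex minorant of $\tilde u$ in the concentric ball $B_{2d}$.

\begin{corollary}\label{convex}
Let $D=B_{2d}$ and $u\in\mathcal D(\Omega)$, with $b<\infty$. If $(dd^cu)^n\le f$ on $\cC$ and $f\in L^2(\cC)$, then \eqref{DD} holds with the same constant and with $f\chi_\cC$ in place of $f$.
\end{corollary}

\begin{proof}
By Theorem \ref{main} the function $u$ is bounded below. If $w=P\tilde u$ vanishes identically, there is nothing to prove. Otherwise $w<0$, and \eqref{contact} gives $(dd^cw)^n\le g:=f\chi_\cC\in L^2(D)$. The function $\Gamma=\Gamma_{u_*}$ is also the largest convex minorant of $w$, so we can run the argument of \cite[Lemma 9]{DD19} with $w$ in place of $u$.

Namely, on a ball $B\subset\subset D$ the convex solution of $\det D^2v=g^2/(4^n(n!)^2)$ with $v=\Gamma$ on $\partial B$ satisfies $(dd^cv)^n\ge g$. By comparison $v\le w$, and hence $v\le\Gamma$. It follows that the Alexandrov measure of $\Gamma$ is at most $g^2/(4^n(n!)^2)$. The Alexandrov maximum principle \cite[Lemma 8]{DD19} concludes the proof.
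\end{proof}

Next we determine the extremals in the ball.

\begin{theorem}\label{equality}
Let $D=B_1$, and suppose that the integral in \eqref{abp} is finite and positive. Then \eqref{abp} is an equality if and only if $P\tilde u=v_F$, with $v_F$ as in \eqref{radial}. In particular, if $\Omega=B_1$, every plurisubharmonic extremal with zero boundary values is radial.
\end{theorem}

\begin{proof}
Let $w=P\tilde u$ and $a=\inf w=\inf\tilde u$. If $w=v_F$, equality is clear. Conversely, equality means that \eqref{ode}, with $F_1=F$ and $s'=0$, becomes an equality as $s\downarrow a$, and that $Y(a+)=0$. Hence
$$(2\pi)^nm(t)=F(|G_t|)=F(Y(t))$$
for almost all $t\in(a,0]$, and for all of them by left continuity. In particular $m$ is continuous. Since $F$ is concave, there is $t_0\in(a,0]$ such that $F$ is strictly increasing on $[0,Y(t_0)]$ and $m$ is constant on $[t_0,0]$. Thus $|G_t|=Y(t)$ for $t\in J:=(a,t_0]\cup\{0\}$, where $G_0=B_1$.

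Let $t\in J$, $t<0$. By \eqref{volume} and Theorem \ref{polya}, $G_t$ is an open subset of full measure of an ellipsoid. Then $w\le t$ on this ellipsoid, and also on its closure, since an ellipsoid is not thin at its boundary points. By the maximum principle $G_t$ is the whole ellipsoid. Moreover $\overline{G_t}\subset G_{t'}$ for $t'>t$.

Composing $w$ with an automorphism of $B_1$ does not change $m$. So by \eqref{volume} no automorphism increases the volume of $G_t$. An automorphism sending $c$ to $0$ has real Jacobian $1+2(n+1)\operatorname{Re}\langle z,c\rangle+O(\|c\|^2)$, and therefore $G_t$ is centered at $0$.

For $s<t$ in $J$ choose linear coordinates in which $G_t$ is the unit ball and $G_s=\{\sum e^{2\alpha_j}|z_j|^2<1\}$, with $\alpha_j>0$. Define $\gamma(z)$ by $\sum e^{-2\alpha_j\gamma}|z_j|^2=1$. This is a convex increasing function of the $\log|z_j|$. It is harmonic along the curves $\zeta\mapsto(e^{\alpha_j\zeta}z_j)_j$, and it differs from $\max_j\alpha_j^{-1}\log|z_j|$ by a bounded function. So $\max\{\gamma,-1\}$ is the relative extremal function of $G_s$ in $G_t$, and $\Capa(G_s,G_t)=(2\pi)^n/\prod\alpha_j$. As $w$ tends to $t$ at $\partial G_t$, (P1) gives $(t-s)^n\Capa(G_s,G_t)\le(2\pi)^nm(t)$. Together with $|G_s|/|G_t|=Y(s)/Y(t)$ this yields
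$$\frac{t-s}{m(t)^{1/n}}\le\Big(\prod_j\alpha_j\Big)^{1/n}\le\frac1n\sum_j\alpha_j=\int_s^tm^{-1/n}\le\frac{t-s}{m(s)^{1/n}}.$$
Put $\delta(s,t)=\max\alpha_j-\min\alpha_j$. This is the oscillation of the logarithm of the ratio of the norms defining $G_s$ and $G_t$, so it satisfies the triangle inequality. By the last display and the continuity of $m$, we have $\delta(s,t)=o(t-s)$ as $t-s\to0$, locally uniformly in $(a,t_0]$. Subdividing $[s,t]$ shows that $\delta=0$ there. If $t_0<0$, then also $\delta(t_0,0)=0$, because $m(t_0)=m(0)$.

Hence all $G_t$, $t\in J$, are balls centered at $0$. The measure $(dd^cw)^n$ is carried by $G_{t_0}$, where $w$ is radial, and it gives mass $F(|B_r|)$ to each $B_r$. So $(dd^cw)^n=(dd^cv_F)^n$, and $w=v_F$ by uniqueness in the Dirichlet problem.
\end{proof}

\begin{remark}
We have $\kappa(n,\infty)=n$ and $\kappa(1,p)=\|\log y\|_{L^q(0,1)}$. We do not know a closed form in general, but $\kappa(n,p)<nq$ for $p<\infty$. Otherwise $\int_0^yg_j\to y^{1/q}$ almost everywhere along some maximizing sequence. By Fatou's lemma this contradicts Hardy's inequality $\int_0^1(\frac1y\int_0^yg_j)^pdy\le q^p$. For $p=2$ the constant in Corollary \ref{Lp} is therefore strictly less than $1/(4\sqrt\pi\sqrt[2n]{n!})$, the limiting optimal constant for convex contact sets in \cite[Remark 11]{DD19}.
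\end{remark}

\begin{remark}
Let $u\in C^2(\Omega)\cap C(\overline\Omega)$ satisfy $\sum a^{j\bar k}u_{j\bar k}\le g$ with $(a^{j\bar k})$ positive definite. Since $dd^cu\ge0$ on $\cC$, Theorem \ref{main} applies with $f=4^nn!\,(g^+/n)^n/\det(a^{j\bar k})$. This gives a sharp form of the linear estimate in \cite{Liu24}.
\end{remark}

By \eqref{radial}, the convergence of the integral in \eqref{abp} is the exact condition on the distribution of $f$ that forces $u$ to be bounded below. It covers densities outside the Orlicz classes of \cite{Kol98,Liu24}, where one assumes that $\int f\,\Psi(\log f)<\infty$ for an increasing $\Psi>0$ with $\int^\infty\Psi^{-1/n}<\infty$.

\begin{example}
Let the rearrangement of $f\chi_\cC$ be $y^{-1}L^{-n-1}(\log L)^{-n\alpha}$ for small $y$, where $L=\log\frac1y$. Then $F^{1/n}$ is comparable to $L^{-1}(\log L)^{-\alpha}$, so \eqref{abp} is finite exactly when $\alpha>1$. The Orlicz condition implies $\int^\infty L^{-n-1}(\log L)^{-n\alpha}\Psi(L/2)\,dL<\infty$. By H\"older's inequality it then forces $\int^\infty L^{-1}(\log L)^{-n\alpha/(n+1)}dL<\infty$, that is, $\alpha>1+\frac1n$.
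\end{example}

For $n=1$ Talenti's theorem allows the upper limit $|D|$ in \eqref{abp}. Berman and Berndtsson \cite{BB14} showed that in higher dimensions the sharp comparison of energies with the ball of equal volume fails. Our last example shows that the volume gives no uniform estimate at all.

\begin{example}
For $n\ge2$ and $L>0$ let
$$u=|z_1\cdots z_n|^2+L^{-2}\sum_{j<n}(\log|z_j|)^2-1,\qquad\Omega=D=\{u<0\}\subset(\C^*)^{n-1}\times\C.$$
This is a bounded hyperconvex domain, $u=0$ on its boundary, and $\sup u^-=1$. The local coordinates $(\log z_1,\dots,\log z_{n-1},z_1\cdots z_n)$ have Jacobian $1$. In them one reads off that $u$ is plurisubharmonic with constant density $f=4^nn!(2L^2)^{1-n}$, and that $|\Omega|=c_nL^{n-1}$. Hence $|\Omega|^{1/q}\|f\|_{L^p(\Omega)}=c_n'L^{1-n}\to0$ as $L\to\infty$. So for no $p$ is there an estimate $\sup u^-\le C(n,p)|\Omega|^{1/(nq)}\|f\|_{L^p(\Omega)}^{1/n}$.
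\end{example}

\end{document}
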